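\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{\mathcal U}
\newcommand{\an}{\mathrm{an}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\MAR}{\mathrm{MA}_{\R}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\supp}{\operatorname{supp}}

\title{Regularity of non-archimedean Monge--Amp\`ere potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the non-archimedean Monge--Amp\`ere equation on an arbitrary polarized projective variety of dimension $n$.

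We prove a \emph{comparison theorem}. For every continuous plurisubharmonic metric, the Monge--Amp\`ere measure agrees on the $n$-dimensional faces of a skeleton with $n!$ times the real Monge--Amp\`ere measure, outside a set of dimension at most $n-1$. No invariance under the retraction is assumed.

We then prove a \emph{partial regularity theorem}. If the measure has a smooth positive density on these faces, then over an open set of full measure the metric factors through the retraction and is a smooth solution of the real Monge--Amp\`ere equation. This gives Li's weak comparison property for all varieties. The case of Calabi--Yau varieties was recently obtained from valuatively independent bases.

The link between the two results is a \emph{Newton--Okounkov body attached to a measure} on a skeleton. It is an open set, its volume is given by the mass of the measure, and the gradient of the potential is the optimal transport map onto it.
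\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The purpose of this paper is to prove a regularity theorem for the non-archimedean Monge--Amp\`ere equation that holds on every projective variety. Our approach goes through a Newton--Okounkov body attached to a measure on a space of valuations.

Two lines of work lead to this problem.
\begin{itemize}
\item Amini and Iriarte \cite{AI} proposed skeleta as the spaces over which Newton--Okounkov bodies should be studied in families. A Monge--Amp\`ere measure on a skeleton distributes the volume of a line bundle among a continuum of valuations. One would like to have a body that records this distribution.
\item Boucksom, Favre and Jonsson \cite{BFJ} solved the non-archimedean Monge--Amp\`ere equation, and noted that their method gives no regularity beyond continuity. The operator is defined by intersection numbers, and it is not evident that a solution satisfies any differential equation. Li \cite{Li23} showed that, for Calabi--Yau varieties, the metric SYZ conjecture reduces to this question.
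\end{itemize}

We now describe our results, and then compare them with what was known.

Throughout, $K$ is a complete non-archimedean field with countable value group. It may be trivially valued, discretely valued, or $\mathbb C_p$, and there is no condition on characteristics. We fix a geometrically integral projective variety $X$ over $K$ of dimension $n\geq1$ and an ample line bundle $L$ on $X$.

\subsection{Skeleta}\label{sec:charts}
Let $\Log=(\log|z_1|,\dots,\log|z_n|)\colon \mathbb G_m^{n,\an}\to\R^n$. This proper map has a canonical section, given by the monomial norms.

A \emph{toric chart} consists of an open set $\U\subset X^\an$, a frame $e$ of $L$ on $\U$, and rational functions $z_1,\dots,z_n$ on $X$ that are regular on $\U$ and identify it with $\Log^{-1}(\sigma)$ for an open convex set $\sigma\subset\R^n$. We view $\sigma$ as a subset of $\U$, the \emph{skeleton} of the chart, and write $r\colon\U\to\sigma$ for the \emph{retraction} given by $\Log$. The basic examples are the following.

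\, -- (Dual cone complexes) Let $K$ be algebraically closed and trivially valued, and let $D$ be a simple normal crossing divisor on a smooth variety $X$. Each open $n$-dimensional cone of the dual cone complex of $D$ is the skeleton of a chart. Up to sign, $r$ is the rank one retraction of \cite{AI}.

\, -- (Semistable models) Let $K$ be discretely valued with algebraically closed residue field. Each open $n$-dimensional face of the dual complex of a strictly semistable model is the skeleton of a chart, and $r$ is the usual retraction.

\, -- (Valuations of maximal rational rank) If $K$ is algebraically closed, every point of $X^\an$ of rational rank $n$ over $K$ lies on the skeleton of a chart (Proposition~\ref{prop:chart}).

A point $x\in\sigma$ is \emph{generic} if $\langle\beta,x\rangle\notin\log|K^\times|$ for all nonzero $\beta\in\Z^n$. The other points form a countable union of hyperplanes.

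\subsection{Comparison theorem}
Let $\phi$ be a continuous plurisubharmonic (psh) metric on $L$, with Monge--Amp\`ere measure $\MA(\phi)$ of mass $(L^n)$. In a toric chart, $\phi$ becomes the function $-\log\|e\|_\phi$, and its restriction
\[u:=\phi|_\sigma\]
is convex. It has a real Monge--Amp\`ere measure $\MAR(u)(E)=|\partial u(E)|$. Let $G\subset\sigma$ be the set of generic points at which $u$ is differentiable. Its complement has Hausdorff dimension at most $n-1$.

\begin{thm}[Comparison theorem]\label{thm:comparison}
For every continuous psh metric $\phi$ and every toric chart,
\[\MA(\phi)=n!\,\MAR(u)\qquad\text{on } G.\]
In particular, the absolutely continuous part of $\MA(\phi)|_\sigma$ is $n!\det(D^2u)\,dx$, where $D^2u$ is the Alexandrov Hessian.
\end{thm}

The equality on all of $\sigma$ is known when $\phi=u\circ r$ \cite{Vil}. A general metric satisfies this condition over no open set, and the two measures can differ on a dense union of hyperplanes (Example~\ref{ex:dense}). The theorem turns the non-archimedean equation into a differential equation.

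\begin{cor}\label{cor:pde}
Let $\sigma_1,\dots,\sigma_k$ be disjoint skeleta of toric charts, and let $\nu=\sum_i f_i\,dx|_{\sigma_i}$ be a positive measure of mass $(L^n)$. A continuous psh metric $\phi$ solves $\MA(\phi)=\nu$ if and only if $n!\det D^2(\phi|_{\sigma_i})=f_i$ almost everywhere, for all $i$.
\end{cor}

\subsection{Partial regularity}
We say that $\phi$ is \emph{skeletal} in a chart if
\[\supp\MA(\phi)\cap\U\subset\sigma.\]
This holds in the first two examples above whenever $\MA(\phi)$ is supported on the dual complex. Nothing is required outside $\U$. Let $R\subset\sigma$ be the largest open set such that $\phi=u\circ r$ on $r^{-1}(R)$.

\begin{thm}[Partial regularity]\label{thm:regularity}
Suppose that $\phi$ is skeletal in a toric chart.
\begin{enumerate}
\item The open set $R$ contains $\MA(\phi)$-almost every point of $G$, and $\MA(\phi)=n!\,\MAR(u)$ on $R$.
\item Suppose that $\MA(\phi)|_\sigma=f\,dx$ with $f$ and $1/f$ locally bounded. There is an open set $\sigma^{\mathrm{reg}}\subset R$, of full Lebesgue measure in $\sigma$, on which $u$ is locally strictly convex, is locally $C^{1,\alpha}$ for some $\alpha>0$, and solves
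\[n!\det D^2u=f.\]
If $f$ is $C^{k,\alpha}$ with $k\geq0$ and $0<\alpha<1$, then $u$ is locally $C^{k+2,\alpha}$ on $\sigma^{\mathrm{reg}}$. If $f$ is smooth, so is $u$ on $\sigma^{\mathrm{reg}}$.
\end{enumerate}
\end{thm}

An exceptional set is needed, even for constant $f$ (Example~\ref{ex:wall}). Part (1) contains the \emph{weak comparison property} of \cite{Li26}, now for arbitrary varieties.

\begin{cor}\label{cor:weak}
Let $K$ be discretely valued with algebraically closed residue field, and let $\mathcal X$ be a strictly semistable model of $X$. Suppose that $\MA(\phi)$ is carried by the $n$-dimensional faces of the dual complex of $\mathcal X$ and is absolutely continuous on them. Then, over an open subset of the dual complex of full $\MA(\phi)$-measure, the potential of $\phi$ factors through the retraction and solves the real Monge--Amp\`ere equation.
\end{cor}

In residue characteristic zero, every such measure of mass $(L^n)$ is the Monge--Amp\`ere measure of a continuous psh metric \cite{BFJ,BGJKM}.

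There is also a statement that involves no chart. It uses the smooth forms of Chambert-Loir and Ducros \cite{CLD}, and is an analogue of the regularity part of Yau's theorem.

\begin{thm}[Generic smoothness]\label{thm:smooth}
Let $K$ be algebraically closed, and let $\phi$ be a continuous psh metric on $L$ such that $\MA(\phi)$ is the measure of a smooth $(n,n)$-form. Then $\phi$ is smooth on an open subset of $X^\an$ of full $\MA(\phi)$-measure.
\end{thm}

\subsection{The Newton--Okounkov body of a measure}
At a generic point $x\in\sigma$, a nonzero section $s$ of $mL$ has one dominant monomial $z^\beta$. The closure of the set of all exponents $\beta/m$ is, up to sign, the Newton--Okounkov body of $L$ for the valuation $x$.

For a skeletal metric $\phi$, we let the valuation depend on the section: the exponent is read where the norm of the section attains its maximum on $\supp\MA(\phi)$. This leads to a set
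\[\Delta(\phi,\sigma)\subset\R^n,\]
defined precisely in Definition~\ref{def:peak}. Since $\MA(\phi)$ determines $\phi$ up to a constant, the set depends only on the measure and the chart. For a Dirac mass at a generic point, it is the interior of the classical body (Example~\ref{ex:dirac}). The next result is the counterpart of Okounkov's volume formula for diffuse measures.

\begin{thm}[Volume formula]\label{thm:body}
Suppose that $\phi$ is skeletal in a toric chart. Then $\Delta=\Delta(\phi,\sigma)$ is open. If moreover $\MA(\phi)(\sigma\setminus G)=0$, for instance if $\MA(\phi)|_\sigma$ is absolutely continuous, then
\[\MA(\phi)(E)=n!\,|\partial u(E)\cap\Delta|\qquad\text{for all Borel sets } E\subset\sigma.\]
In that case $n!\,|\Delta|=\MA(\phi)(\sigma)$, and $\nabla u$ is the Brenier map from $\MA(\phi)|_\sigma$ to $n!$ times the Lebesgue measure on $\Delta$.
\end{thm}

The proofs rest on the following observation. An approximating section $s$ usually cannot be chosen to touch $\phi$ at a prescribed point. However, we can multiply a power of $s$ by monomials carrying a small fraction $\eta$ of the degree, and raise the product until it touches $u$. The contact points obtained in this way have measure at least a constant times $\eta^n$, \emph{however accurate the approximation is}. They therefore meet any given compact set of positive measure, once the approximation is good enough. At a generic contact point the product is a monomial, and the geometry is toric.

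\subsection{Related work}
Vilsmeier \cite{Vil} compared the real and non-archimedean operators for metrics that factor through a retraction, and deduced regularity on curves. Invariant solutions on toric and abelian varieties are described in \cite{BPS,Liu,BGJK}.

The comparison property was introduced by Li \cite{Li23}, and was first verified for families of Calabi--Yau hypersurfaces; see \cite{HJMM,AH}. The closest result to ours is \cite{Li26}. There, Li proves the weak comparison property for absolutely continuous measures on the essential skeleton of a maximally degenerate Calabi--Yau variety over $\mathbb C(\!(t)\!)$. He also describes the solution by optimal transport, using Okounkov bodies. His proof needs valuatively independent bases, which Blum and Liu \cite{BL} construct for Calabi--Yau varieties by birational geometry. We use no distinguished basis and no hypothesis on the canonical class. In particular, Corollary~\ref{cor:weak} and \cite{Li23} give a proof of the metric SYZ theorem of \cite{Li26,BL} that does not use \cite{BL}. Theorem~\ref{thm:comparison} appears to be new in the Calabi--Yau case as well.

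Amini, Piquerez and Wu \cite{APW} show that the Monge--Amp\`ere equation on a fixed tropical variety of dimension at least two generally has no solution for some measures. We work on $X^\an$ itself, and our sections have unbounded degree. Okounkov bodies for finitely many valuations are studied in \cite{Tru}, and are used for quasi-monomial Monge--Amp\`ere equations in \cite{RW}.

Several of our tools are adapted from elsewhere. Lemma~\ref{lem:sliding} is a form of the Alexandrov--Bakelman--Pucci argument, as used in \cite{Sav}. Lemma~\ref{lem:gap} is essentially in \cite[\S7]{BFJ}, and it also plays a key role in \cite{Li26}. Multiplying by sections with affinely independent exponents is standard in the theory of Newton--Okounkov bodies \cite{LM}. The final step in Theorem~\ref{thm:regularity} is Caffarelli's interior regularity theory \cite{Caf1,Caf2}.

We do not treat faces of dimension less than $n$, and we do not know whether differentiability can be dropped from the definition of $G$.

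\subsection{Organization of the paper}
Sections~\ref{sec:sections} and~\ref{sec:measures} contain the preliminaries on sections and on Monge--Amp\`ere measures. Section~\ref{sec:sliding} proves the sliding lemma, which is applied in Section~\ref{sec:comparison} to the comparison theorem and in Section~\ref{sec:body} to the volume formula. The regularity theorems are deduced in Section~\ref{sec:regularity}. Section~\ref{sec:examples} gives two examples.

\subsection*{Basic notations}
Line bundles and metrics are written additively. Thus a nonzero section $s$ of $mL$ gives a singular metric $\frac1m\log|s|$ on $L$, and the difference of two metrics on $L$ is a function on $X^\an$. We write $|A|$ for Lebesgue measure and $\partial h$ for the subdifferential of a convex function $h$. A \emph{cube} $Q$ is closed and has nonempty interior $Q^\circ$.

From now on we fix $\phi$ and, except in the proof of Theorem~\ref{thm:smooth}, a toric chart. We put
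\[\mu=\MA(\phi),\qquad S=\supp\mu,\qquad \lambda=n!\,\MAR(u).\]

\section{Sections in a toric chart}\label{sec:sections}
This section introduces the families of sections from which our test metrics are built.

\subsection{Metrics and Laurent expansions}
A \emph{Fubini--Study metric} on $L$ has the form
\[\max_j\Bigl(\tfrac1m\log|s_j|+c_j\Bigr),\]
where the $s_j\in H^0(X,mL)$ are finitely many nonzero sections without common zero and $c_j\in\R$. A \emph{continuous psh metric} is a uniform limit of such metrics. A \emph{PL function} is a difference of two Fubini--Study metrics on $aL$, for some integer $a\geq1$. The PL functions form a dense $\Q$-subspace of $C^0(X^\an)$, stable under $\max$ and $\min$ \cite[\S5]{BE}.

A nonzero section $s$ of $mL$ has a Laurent expansion $s/e^m=\sum_\beta c_\beta z^\beta$ on $\U$, and
\[\log|s|(x)=\max_\beta\bigl(\log|c_\beta|+\langle\beta,x\rangle\bigr)\quad(x\in\sigma),\qquad \log|s|\leq(\log|s|)\circ r.\]
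On a compact subset of $\sigma$, only finitely many terms contribute to the maximum. It follows that $u$ is convex and that
\begin{equation}\label{eq:retraction}
\phi\leq u\circ r\quad\text{on }\U.
\end{equation}

We say that $s$ is \emph{monomial over} $W\subset\sigma$, with \emph{exponent} $\beta/m$, if the term of index $\beta$ is strictly larger than the others at every point of $W$. In that case $\log|s|=\log|c_\beta|+\langle\beta,r\rangle$ on all of $r^{-1}(W)$. Every nonzero section is monomial over a neighborhood of each generic point.

\subsection{Real sections and their envelopes}
\begin{defn}
A \emph{real section} of $L$ is a singular metric
\[\theta=c+\sum_{i=0}^k\frac{a_i}{m_i}\log|s_i|,\qquad a_i>0,\quad\sum_i a_i=1,\quad c\in\R,\]
where the $s_i$ are nonzero sections of $m_iL$. A \emph{compact family} is obtained by fixing the $s_i$ and letting $(a,c)$ run over a compact set of such parameters. An \emph{elementary envelope} is the supremum of finitely many compact families.
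\end{defn}

The function $\theta-\phi$, with values in $[-\infty,\infty)$, is jointly continuous in $(a,c)$ and in the point of $X^\an$.

\begin{lem}\label{lem:envelope}
Let $\Theta$ be an elementary envelope.
\begin{enumerate}
\item For every continuous psh metric $\psi$, the metric $\max(\Theta,\psi)$ is continuous and psh.
\item The function $\Theta|_\sigma$ is convex. If all the sections involved in $\Theta$ are monomial over $W$, then $\Theta=\Theta|_\sigma\circ r$ on $r^{-1}(W)$. This applies to some neighborhood $W$ of each generic point.
\end{enumerate}
\end{lem}
\begin{proof}
By joint continuity and compactness, $\max(\Theta,\psi)$ is a uniform limit of maxima of $\psi$ and finitely many real sections with rational weights. Each such real section has the form $\frac1m\log|s|+c$, which gives (1). Part (2) holds for each real section, and only finitely many sections are involved.
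\end{proof}

\begin{defn}
A \emph{monomial simplex} over a cube $Q\subset\sigma$ is a family $t_0,\dots,t_n$ of sections of some $m_0L$ that are monomial over $Q$ and have affinely independent exponents. Let $P$ be the interior of the convex hull of these exponents. For $q\in P$, we denote by $\tau_q$ the real section formed with $t_0,\dots,t_n$ such that
\[\tau_q=\langle q,r\rangle\quad\text{on } r^{-1}(Q).\]
\end{defn}

Monomial simplices exist over small cubes centered at any generic point. Indeed, since $L$ is ample, we can choose $t_0\neq0$ such that all $t_i:=z_it_0$ are regular sections.

\section{Monge--Amp\`ere measures}\label{sec:measures}
We state the known results that we need, and then draw some standard consequences.

\subsection{The real operator}
For a convex function $h$ on an open convex set, $\MAR(h)$ is a Radon measure, and the slopes that belong to $\partial h(x)$ for two different points $x$ form a null set. We have $\MAR(h+h')\geq\MAR(h)+\MAR(h')$. For these facts, see \cite[Chapter 2]{Fig}. The absolutely continuous part of $\MAR(h)$ is $\det(D^2h)\,dx$ \cite[\S4]{McC}.

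We call $x\in\sigma$ \emph{exposed} if $u$ is differentiable at $x$ and the tangent plane at $x$ meets the graph of $u$ only over $x$. By the above, $\lambda$-almost every point of differentiability is exposed. Recall also that $\partial u(y)$ tends to $\{\nabla u(x)\}$ when $y$ tends to a point of differentiability $x$.

\subsection{The non-archimedean operator}
The following properties hold for continuous psh metrics on ample $\Q$-line bundles. For (M1) and (M2), see \cite[\S5]{CLD} and \cite[\S8.1]{BE}.
\begin{itemize}
\item[(M1)] Mixed Monge--Amp\`ere measures are positive, symmetric and multilinear, and their masses are the intersection numbers. They are weakly continuous under uniform convergence, are compatible with extension of the ground field, and do not charge proper Zariski closed subsets.
\item[(M2)] (Locality) The restriction of $\MA(\psi)$ to an open set $O$ depends only on the analytic space $O$ and the metrized line bundle on it. Adding a constant to $\psi$ does not change it.
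\item[(M3)] (Toric formula) If $\psi=h\circ r$ on an open set $O\subset r^{-1}(W)$, with $h$ convex on $W$, then $\MA(\psi)|_O$ is the measure $n!\,\MAR(h)$ on $O\cap\sigma$. This follows from (M2) and the toric case; see \cite[\S4.7]{BPS} and \cite{Vil,BGJK}.
\item[(M4)] (Uniqueness) Over an algebraically closed, nontrivially valued field, two continuous psh metrics on $L$ with the same Monge--Amp\`ere measure differ by a constant \cite[\S2]{YZ}.
\item[(M5)] (Orthogonality) For every continuous metric $g$ on $L$ and every $\delta>0$, there is a Fubini--Study metric $\psi\leq g$ with $\int(g-\psi)\,\MA(\psi)<\delta$.
\end{itemize}
Property (M5) holds over every non-archimedean field and does not need continuity of envelopes. It is stated in \cite[\S2]{BJ}, as a consequence of \cite{BE,BGM}, for semipositive PL metrics. These are uniform limits of Fubini--Study metrics, which gives the form above. We use (M4) and (M5) only from Section~\ref{sec:body} on.

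\begin{lem}\label{lem:principles}
Let $\psi,\psi'$ be continuous psh metrics on the same ample $\Q$-line bundle.
\begin{enumerate}
\item If $\psi\leq\psi'$, then $\MA(\psi)\leq\MA(\psi')$ on the set $\{\psi=\psi'\}$.
\item The set $E=\{\psi<\psi'\}$ satisfies $\MA(\psi')(E)\leq\MA(\psi)(E)$.
\item If $\psi\leq\psi'$ on $\supp\MA(\psi')$, then $\psi\leq\psi'$ everywhere.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\psi_\varepsilon=\max(\psi+\varepsilon,\psi')$ for $\varepsilon>0$.

(1) Let $C\subset\{\psi=\psi'\}$ be compact. By (M2), $\MA(\psi_\varepsilon)(C)=\MA(\psi)(C)$. Since $\psi_\varepsilon\to\psi'$ uniformly as $\varepsilon\to0$, this number is at most $\MA(\psi')(C)$.

(2) The measure $\MA(\psi_\varepsilon)$ agrees with $\MA(\psi')$ on $\{\psi+\varepsilon<\psi'\}$ and with $\MA(\psi)$ on $\{\psi+\varepsilon>\psi'\}$. All three measures have the same mass. Hence $\MA(\psi')\{\psi+\varepsilon<\psi'\}\leq\MA(\psi)(E)$, and we let $\varepsilon\to0$.

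(3) After extending the ground field, we may use (M4). The metric $\max(\psi,\psi'+\varepsilon)$ equals $\psi'+\varepsilon$ near $\supp\MA(\psi')$. Its measure therefore dominates $\MA(\psi')$, and so equals it. By (M4), it equals $\psi'+\varepsilon$ everywhere.
\end{proof}

\subsection{Contact sets of envelopes}
For a continuous metric $g$, let $\mathrm P(g)$ be the supremum of the Fubini--Study metrics $\psi\leq g$.

\begin{lem}\label{lem:gap}
Let $\chi$ be a PL function, and put $Z_\varepsilon=\{\mathrm P(\phi+\varepsilon\chi)=\phi+\varepsilon\chi\}$ for rational $\varepsilon>0$. Then $\mu(X^\an\setminus Z_\varepsilon)\to0$ as $\varepsilon\to0$.
\end{lem}
\begin{proof}
Write $\chi=\psi^+-\psi^-$ with $\psi^\pm$ Fubini--Study metrics on $aL$, and put $g=\phi+\varepsilon\chi$. Given $\delta>0$, use (M5) to choose $\psi\leq g$ with $\int(g-\psi)\,\MA(\psi)<\delta^2$. The set
\[E=\{\psi>g-\delta\}=\{\phi+\varepsilon\psi^+<\psi+\varepsilon\psi^-+\delta\}\]
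has $\MA(\psi)$-measure at least $(L^n)-\delta$. By (M1) and Lemma~\ref{lem:principles}(2),
\[(L^n)-\delta\leq\MA(\psi+\varepsilon\psi^-)(E)\leq\MA(\phi+\varepsilon\psi^+)(E)\leq\mu(E)+\bigl((1+a\varepsilon)^n-1\bigr)(L^n).\]
The open sets $\{\mathrm P(g)>g-\delta\}$ contain the corresponding sets $E$, and they decrease to $Z_\varepsilon$ as $\delta\to0$. Thus $\mu(X^\an\setminus Z_\varepsilon)\leq((1+a\varepsilon)^n-1)(L^n)$.
\end{proof}

\section{The sliding lemma}\label{sec:sliding}
This section is about real convex functions only. For a cube $Q\subset\sigma$ and $p\in\R^n$, put
\[u^*(p)=\max_{y\in Q}\bigl(\langle p,y\rangle-u(y)\bigr),\qquad \ell_p=\langle p,\cdot\rangle-u^*(p).\]
If $p\in\partial u(x)$ with $x\in Q$, then $\ell_p$ is the supporting affine function of slope $p$ at $x$.

\begin{lem}[Sliding lemma]\label{lem:sliding}
Let $F\subset Q^\circ$ be a compact set of exposed points with $\lambda(F)>0$. Put $A=\nabla u(F)$, and let $0<\eta<1$. There is $\delta_0>0$ with the following property.

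Let $g$ be a continuous convex function on $Q$ such that $g\leq u$ on $Q$ and $g\geq u-\delta_0$ on $F$. Then there is a compact set $F'\subset F$ with $\lambda(F')>0$ such that each point of $F'$ is, for some $p\in A$, the unique maximum point on $Q$ of
\[\Phi_p:=(1-\eta)g+\eta\langle p,\cdot\rangle-u.\]
\end{lem}
\begin{proof}
The set $A$ is compact and $|A|>0$. Choose an open set $O$ with $F\subset O\subset Q^\circ$ and
\begin{equation}\label{eq:O}
\MAR(u)(O\setminus F)<\tfrac12\eta^n|A|.
\end{equation}
The points of $F$ are exposed. By compactness, there is $\kappa>0$ such that $u-\ell_p\geq\kappa$ on $Q\setminus O$ for all $p\in A$. We take $\delta_0<\eta\kappa$.

For $p\in A$, we have
\[\Phi_p-\eta u^*(p)=(1-\eta)(g-u)+\eta(\ell_p-u).\]
This is at least $-\delta_0$ at the point of $F$ with gradient $p$, and at most $-\eta\kappa$ on $Q\setminus O$. So $\Phi_p$ attains its maximum only in $O$.

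The function $M(p)=\max_Q\Phi_p$ is convex on $\R^n$, and $\eta y\in\partial M(p)$ for every maximum point $y$ of $\Phi_p$. The maximum point is therefore unique for almost all $p$. Choose a compact set $A'\subset A$ with $|A'|\geq\frac12|A|$ on which it is unique, and call it $y(p)$. The map $y$ is continuous on $A'$, so $C=y(A')$ is a compact subset of $O$.

Put $h=\max_{p\in A'}\bigl(\eta\langle p,\cdot\rangle-M(p)\bigr)$. Then $(1-\eta)g+h\leq u$ on $Q$, with equality on $C$. Moreover $\eta p\in\partial h(y(p))$ for $p\in A'$. It follows that
\[\MAR(u)(C)\geq\MAR\bigl((1-\eta)g+h\bigr)(C)\geq\MAR(h)(C)\geq\eta^n|A'|\geq\tfrac12\eta^n|A|.\]
By \eqref{eq:O}, the set $F'=C\cap F$ has positive measure.
\end{proof}

\section{The comparison theorem}\label{sec:comparison}
We now prove Theorem~\ref{thm:comparison}. It suffices to prove that $\mu=\lambda$ on $G_Q:=G\cap Q^\circ$, for a small cube $Q$ centered at a given generic point. We choose $Q$ so that some section $t$ of some $m_0L$ is monomial over $Q$. Let $q_0$ be its exponent.

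\subsection{Reduction to a large monomial simplex}
We first show that we may assume the existence of a monomial simplex over $Q$ with
\begin{equation}\label{eq:large}
\partial u(Q)\subset P.
\end{equation}

Let $X'\subset X\times\PP^n$ be the closure of the graph of $[1:z_1:\dots:z_n]$. The projection $\pi\colon X'\to X$ is an isomorphism over $\U$. Let $H$ be the pullback of $\mathcal O(n+1)$ to $X'$, with frame $Z_0\cdots Z_n$ on $\U$. The exponents $v_i$ of the sections $Z_i^{n+1}$ span a simplex that contains $0$ in its interior. For large $b\in\R$, the Fubini--Study metric
\[\psi_H=\max\bigl(\log|Z_0\cdots Z_n|,\ \max_i\log|Z_i^{n+1}|-b\bigr)\]
vanishes over a neighborhood of $Q$.

For an integer $N\geq1$, the line bundle $L'=\pi^*L+NH$ is ample, and $\phi'=\pi^*\phi+N\psi_H$ is a continuous psh metric on it. Over a neighborhood of $Q$, the metrics $\phi$ and $\phi'$ are given by the same function. By (M2), they have the same measure there. The sections $\pi^*t\cdot Z_i^{(n+1)Nm_0}$ form a monomial simplex with vertices $q_0+Nv_i$, and this satisfies \eqref{eq:large} for large $N$. We shrink $\sigma$ around $Q$ and replace $(X,L,\phi)$ by $(X',L',\phi')$.

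\subsection{The upper bound}
The elementary envelope $\Theta=\sup_{p\in\partial u(Q)}(\tau_p-u^*(p))$ equals $u\circ r$ on $r^{-1}(Q)$. By \eqref{eq:retraction}, so does the continuous psh metric $\max(\Theta,\phi)$. This metric dominates $\phi$ and agrees with it on $Q$. Lemma~\ref{lem:principles}(1) and (M3) give $\mu\leq\lambda$ on $Q^\circ$.

\subsection{The lower bound}
For $\delta>0$, let $\mathcal E_\delta$ be the set of elementary envelopes $\Theta$ such that
\[\Theta\leq u\ \text{ on } Q,\qquad \Theta\leq\phi+\delta\ \text{ on } X^\an.\]
It is nonempty and stable under finite maxima.

\begin{prop}\label{prop:exhaustion}
For every $\delta>0$, we have $\sup_{\Theta\in\mathcal E_\delta}\lambda\bigl(G_Q\cap\{\Theta=u\}\bigr)=\lambda(G_Q)$.
\end{prop}
\begin{proof}
Take an increasing sequence $\Theta_k$ in $\mathcal E_\delta$ along which the supremum is approached. Suppose that the supremum is less than $\lambda(G_Q)$. Then there is a compact set $F\subset G_Q$ of exposed points, with $\lambda(F)>0$, that is disjoint from all the sets $\{\Theta_k=u\}$. It suffices to find $\Theta\in\mathcal E_\delta$ with $\lambda(F\cap\{\Theta=u\})>0$, since $\max(\Theta_k,\Theta)$ would then exceed the supremum for large $k$.

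Put $A=\nabla u(F)$ and
\[C_0=\sup_{p\in A}\ \sup_{X^\an}\bigl(\tau_p-u^*(p)-\phi\bigr)<\infty.\]
Fix $0<\eta<1$ with $\eta C_0\leq\delta/2$. Let $\delta_0\leq\delta/2$ be given by Lemma~\ref{lem:sliding}. Choose a Fubini--Study metric $\psi$ with $\phi-\delta_0\leq\psi\leq\phi$, and apply that lemma to $g=\psi|_Q$. With $M(p)=\max_Q\Phi_p$, put
\[\Theta=(1-\eta)\psi+\sup_{p\in A}\bigl(\eta\tau_p-M(p)\bigr).\]
This is an elementary envelope. By the definition of $M$, we have $\Theta\leq u$ on $Q$, with equality on the set $F'$ of the lemma. Finally, $M(p)\geq\eta u^*(p)-\delta_0$ for $p\in A$. Hence $\Theta-\phi\leq\eta C_0+\delta_0\leq\delta$ on $X^\an$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Let $F\subset G_Q$ be compact and let $\delta>0$. By Proposition~\ref{prop:exhaustion}, there is $\Theta\in\mathcal E_\delta$ such that $F_\delta=F\cap\{\Theta=u\}$ satisfies $\lambda(F_\delta)\geq\lambda(F)-\delta$. The metric
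\[\phi_\delta=\max(\phi,\Theta+\delta)\]
is continuous and psh, and $\phi\leq\phi_\delta\leq\phi+2\delta$.

Each $x\in F_\delta$ is generic. By Lemma~\ref{lem:envelope}(2), we have $\phi_\delta=\Theta|_\sigma\circ r+\delta$ on a neighborhood of $x$ in $X^\an$. The convex function $\Theta|_\sigma$ touches $u$ from below at $x$, so its subdifferential at $x$ is $\{\nabla u(x)\}$. By (M3),
\[\MA(\phi_\delta)(F)\geq\MA(\phi_\delta)(F_\delta)=n!\,|\nabla u(F_\delta)|\geq\lambda(F)-\delta.\]
Since $\MA(\phi_\delta)\to\mu$ weakly and $F$ is compact, we get $\mu(F)\geq\lambda(F)$. Together with the upper bound, this proves that $\mu=\lambda$ on $G_Q$.

The last assertion of the theorem follows because $\sigma\setminus G$ is Lebesgue null.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pde}]
Necessity is immediate from the theorem. Conversely, the equations imply $\MA(\phi)\geq\nu$, and the two measures have the same mass.
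\end{proof}

\section{The Newton--Okounkov body of a measure}\label{sec:body}
In this section $\phi$ is skeletal, that is, $S\cap\U\subset\sigma$. The envelopes of Section~\ref{sec:comparison} were allowed to exceed $\phi$ by $\delta$. We now construct real sections that stay below $\phi$ on all of $X^\an$.

\subsection{Peak sections}
\begin{defn}\label{def:peak}
A real section $\theta=c+\sum_i\frac{a_i}{m_i}\log|s_i|$ is a \emph{peak section} if there is an open convex set $W\subset\sigma$ such that
\begin{enumerate}
\item each $s_i$ is monomial over $W$, and the exponents $p_i$ of the $s_i$ affinely span $\R^n$;
\item $\sup_{S\setminus W}(\theta-\phi)<\sup_S(\theta-\phi)$.
\end{enumerate}
Its \emph{exponent} is $\sum_i a_ip_i$. The \emph{Newton--Okounkov body} $\Delta=\Delta(\phi,\sigma)$ is the set of exponents of peak sections.
\end{defn}

\begin{example}\label{ex:dirac}
Suppose that $S=\{x\}$ with $x\in\sigma$ generic. Then (2) only says that $x\in W$. So $\Delta$ is the interior of the convex hull of the exponents at $x$ of all sections of all multiples of $L$.
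\end{example}

\begin{lem}\label{lem:open}
Let $p_0\in\Delta$. There are a closed ball $B\subset\Delta$ centered at $p_0$, an open convex set $W\subset\sigma$, and a compact family $(\theta_p)_{p\in B}$ formed with sections monomial over $W$, such that for all $p\in B$:
\begin{enumerate}
\item $\theta_p\leq\phi$ on $X^\an$;
\item on $r^{-1}(W)$ we have $\theta_p=l_p\circ r$, where $l_p$ is an affine function of slope $p$ that supports $u$ at a point of $W$.
\end{enumerate}
In particular, $\Delta$ is open and contained in $\partial u(\sigma)$.
\end{lem}
\begin{proof}
Take a peak section with exponent $p_0$, and let $W$ be as in Definition~\ref{def:peak}. Since the $p_i$ affinely span $\R^n$, we can vary the weights affinely to obtain real sections $\theta_p$ of exponent $p$, for $p$ near $p_0$.

The set $S\setminus W=S\setminus r^{-1}(W)$ is compact, because $\phi$ is skeletal. By joint continuity, condition (2) of the definition persists for $p$ in a small ball $B$, and $\sup_S(\theta_p-\phi)$ is continuous in $p$. Normalize this supremum to be $0$. Lemma~\ref{lem:principles}(3), applied to $\max(\theta_p,\phi)$ and $\phi$, shows that $\theta_p\leq\phi$ everywhere. Equality holds at a point of $S\cap W$, and $\theta_p$ is affine of slope $p$ over $W$.
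\end{proof}

\subsection{Existence of peak sections}
\begin{prop}\label{prop:peak}
For $\mu$-almost every $x\in G$, we have $\nabla u(x)\in\Delta$.
\end{prop}
\begin{proof}
Suppose not. By Theorem~\ref{thm:comparison}, $\mu=\lambda$ on $G$. So there is a compact set $F_0\subset G$ of exposed points with
\[\mu(F_0)>0,\qquad \nabla u(F_0)\cap\Delta=\varnothing.\]
Replacing $F_0$ by the support of $\mu|_{F_0}$, we may assume that $F_0\subset S$ and that every nonempty relatively open subset of $F_0$ has positive measure. We will construct a peak section with exponent in $\nabla u(F_0)$.

\emph{Step 1: choice of a cube and a cutoff.}
Pick $x_0\in F_0$, and a monomial simplex with $t_i=z_it_0$ over a cube $Q$ centered at $x_0$. Choose $b\in\Q^n$ with $\nabla u(x_0)-b\in P$. Since $u$ is differentiable at $x_0$, we can shrink $Q$ so that $\partial u(Q)-b\subset P$. Choose a compact set $F_1\subset F_0\cap Q^\circ$ with $\mu(F_1)>0$, and put
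\[C_0=\sup_{p\in\partial u(Q)}\ \sup_{X^\an}\bigl(\tau_{p-b}-u^*(p)-\phi\bigr)<\infty.\]
We claim that there is a PL function $\chi$ such that
\begin{equation}\label{eq:chi}
\chi=\langle b,\cdot\rangle\text{ on } F_1,\qquad \chi\leq\langle b,\cdot\rangle\text{ on } Q,\qquad \chi\leq-C_0-1\text{ outside } r^{-1}(Q^\circ).
\end{equation}
Let $\rho$ be a Fubini--Study metric on $m_0L$ that lies below all the $\log|t_i|$ on the compact set $r^{-1}(Q)$. The PL function
\[\chi_1=\sum_{i=1}^n b_i\bigl(\max(\log|t_i|,\rho)-\max(\log|t_0|,\rho)\bigr)\]
equals $\langle b,r\rangle$ on $r^{-1}(Q)$. By density, there is a PL function $\chi_2$ with $\chi_2>\chi_1$ on $F_1$ and $\chi_2<-C_0-1$ outside $r^{-1}(Q^\circ)$. Take $\chi=\min(\chi_1,\chi_2)$.

\emph{Step 2: sliding.}
By Lemma~\ref{lem:gap}, there are a rational $\varepsilon>0$ and a compact set $F\subset F_1\cap Z_\varepsilon$ with $\lambda(F)=\mu(F)>0$. Put $\eta=\varepsilon/(1+\varepsilon)$, so that $(1-\eta)\varepsilon=\eta$. Let $\delta_0<\eta$ be given by Lemma~\ref{lem:sliding} for $F$ and $\eta$.

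The compact set $F$ lies in $Z_\varepsilon$, and Fubini--Study metrics are stable under finite maxima. So there is a Fubini--Study metric $\psi$ with
\[\psi\leq\phi+\varepsilon\chi\ \text{ on } X^\an,\qquad \psi\geq\phi+\varepsilon\chi-\delta_0\ \text{ on } F.\]
By \eqref{eq:chi}, the convex function $g=\psi|_Q-\varepsilon\langle b,\cdot\rangle$ satisfies the hypotheses of Lemma~\ref{lem:sliding}. We obtain $p\in\nabla u(F)$ and $x\in F$ such that $x$ is the unique maximum point of $\Phi_p$ on $Q$.

\emph{Step 3: the maximum is global.}
Put $\Psi=(1-\eta)\psi+\eta\tau_{p-b}$. On $Q$ we have $\Psi-\phi=\Phi_p$. Comparing with the point of $F$ of gradient $p$, we find
\[(\Psi-\phi)(x)\geq\eta u^*(p)-\delta_0>\eta\bigl(u^*(p)-1\bigr).\]
Outside $r^{-1}(Q^\circ)$, on the other hand,
\[\Psi-\phi\leq\eta\chi+\eta(\tau_{p-b}-\phi)\leq\eta\bigl(u^*(p)-1\bigr).\]
Since $S\cap r^{-1}(Q^\circ)\subset Q$, the point $x$ is the unique maximum point of $\Psi-\phi$ on $S$.

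Write $\psi=\max_j(\frac1m\log|s_j|+c_j)$, and choose $j$ that attains the maximum at $x$. The real section
\[\theta=(1-\eta)\Bigl(\tfrac1m\log|s_j|+c_j\Bigr)+\eta\tau_{p-b}\]
satisfies $\theta\leq\Psi$, with equality at $x$. As $x$ is generic, the sections $s_j,t_0,\dots,t_n$ are monomial over an open convex neighborhood $W\subset Q$ of $x$. The set $S\setminus W$ is compact and does not contain $x$, so $\theta$ is a peak section.

On $W$, the function $\theta$ is affine and $\theta-u$ is maximal at $x$. The exponent of $\theta$ is therefore $\nabla u(x)$. This contradicts the choice of $F_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:body}}
Openness was shown in Lemma~\ref{lem:open}. For a Borel set $E\subset G$, Theorem~\ref{thm:comparison} and Proposition~\ref{prop:peak} give
\[\mu(E)=n!\,|\nabla u(E)|=n!\,|\nabla u(E)\cap\Delta|.\]
Assume now that $E_0=\sigma\setminus G$ has $\mu(E_0)=0$. It remains to show that $\partial u(E_0)\cap\Delta$ is null. Since $\Delta$ is covered by countably many balls $B$ as in Lemma~\ref{lem:open}, it suffices to treat one of them.

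Put $\Theta=\sup_{p\in B}\theta_p\leq\phi$ and $C=\{x\in W:\Theta(x)=u(x)\}$. Apply Lemma~\ref{lem:principles}(1) to $\max(\Theta,\phi-1)\leq\phi$. Together with (M3), it gives $n!\,\MAR(\Theta|_\sigma)\leq\mu$ on $C$.

Almost every $p\in B\cap\partial u(E_0)$ is a subgradient of $u$ at only one point $x$. By Lemma~\ref{lem:open}(2), this point lies in $C\cap E_0$, and $p\in\partial(\Theta|_\sigma)(x)$. Hence
\[n!\,|B\cap\partial u(E_0)|\leq\mu(C\cap E_0)=0.\]
This proves the formula. Since $\Delta\subset\partial u(\sigma)$, it follows that $\nabla u$ pushes $\mu|_\sigma$ forward to $n!$ times the Lebesgue measure on $\Delta$. Being the gradient of a convex function, it is the Brenier map. \qed

\section{Partial regularity}\label{sec:regularity}
The openness of $\Delta$ now turns the almost everywhere statement of Proposition~\ref{prop:peak} into a statement over an open set.

\subsection{Proof of Theorem~\ref{thm:regularity}}
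(1) By Theorem~\ref{thm:comparison} and Proposition~\ref{prop:peak}, $\mu$-almost every $x\in G$ is exposed and satisfies $\nabla u(x)\in\Delta$. Fix such a point, and apply Lemma~\ref{lem:open} to $p_0=\nabla u(x)$. The function $l_{p_0}$ supports $u$ at a point of $W$. Since $x$ is exposed, that point is $x$, so $x\in W$. As $u$ is differentiable at $x$, there is an open neighborhood $W'\subset W$ of $x$ with $\partial u(W')\subset B$.

Let $y\in r^{-1}(W')$ and choose $p\in\partial u(r(y))$. There is only one supporting affine function of slope $p$, namely $l_p$. Therefore
\[\phi(y)\geq\theta_p(y)=l_p(r(y))=u(r(y)).\]
With \eqref{eq:retraction}, this gives $\phi=u\circ r$ over $W'$. Thus $x\in R$. The equality of the measures on $R$ is (M3).

(2) The measure $\mu|_\sigma$ is now equivalent to Lebesgue measure. So Lebesgue almost every $x\in\sigma$ is exposed and lies in $R$. Let $l$ be the tangent affine function at such a point. For small $\varepsilon>0$, the convex open set $\Omega_x=\{u<l+\varepsilon\}$ is relatively compact in $R$.

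On $\Omega_x$, the function $u$ is an Alexandrov solution of $n!\det D^2u=f$ with affine boundary values, and $f$ lies between two positive constants. By Caffarelli's theorems \cite{Caf1,Caf2}, see \cite[Chapter 4]{Fig}, such a solution is strictly convex and locally $C^{1,\alpha}$ for some $\alpha>0$. It is locally $C^{k+2,\alpha}$ if $f$ is $C^{k,\alpha}$ with $0<\alpha<1$. We let $\sigma^{\mathrm{reg}}$ be the union of the sets $\Omega_x$. \qed

\medskip
Corollary~\ref{cor:weak} follows by applying part (1) to each open $n$-dimensional face, with $e$ a local generator of a model of $L$ on $\mathcal X$.

\subsection{Proof of Theorem~\ref{thm:smooth}}
We need the following known description of the points of maximal rational rank.

\begin{prop}\label{prop:chart}
Let $K$ be algebraically closed, and let $x\in X^\an$ be a point such that the group $|\mathcal H(x)^\times|/|K^\times|$ has rational rank $n$. Then $x$ is a generic point of the skeleton of a toric chart, and the sets $r^{-1}(W)$, with $W\ni x$ open in $\sigma$, form a basis of neighborhoods of $x$.
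\end{prop}
\begin{proof}
By Abhyankar's inequality, $x$ is a valuation on $K(X)$ with the same residue field as $K$, and the group $|K(X)^\times|/|K^\times|$ is finitely generated. This group is torsion free, since $|K^\times|$ is divisible. Choose $z_1,\dots,z_n\in K(X)$ whose values form a basis of it.

The finite extension $K(X)/K(z_1,\dots,z_n)$ then has ramification index and residue degree one. It has no defect, by the generalized stability theorem \cite{Kuh}. So $K(X)$ lies in the henselization of $K(z_1,\dots,z_n)$. The map $z$ is therefore \'etale at $x$, and $\mathcal H(x)=\mathcal H(z(x))$. By \cite[Theorem 3.4.1]{Ber}, it is a local isomorphism at $x$.

Finally, $\Log(z(x))$ is generic, so its fiber under $\Log$ is the single point $z(x)$. Since $\Log$ is proper, the preimages of small open cubes form a basis of neighborhoods of $z(x)$. The line bundle $L$ is trivial on a small enough one.
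\end{proof}

Let $\omega$ be the smooth form whose measure is $\mu$. Recall from \cite{CLD} that $\omega$ is locally the pullback of a smooth superform by a map $(\log|f_1|,\dots,\log|f_N|)$, with the $f_i$ invertible analytic functions. Its measure is carried by $n$-dimensional polyhedra on each of which some $n$ of the $\log|f_i|$ are coordinates, and it is absolutely continuous in these coordinates. As $|K^\times|$ is countable, $\mu$-almost every point has rational rank $n$.

Around such a point, choose a toric chart on which one description of $\omega$ is valid. Each $f_i$ is a unit on $\U$, so $\log|f_i|$ is an affine function of $r$. Thus $\omega$ is the pullback by $r$ of a smooth superform on $\sigma$. This means that $\mu|_\U=f\,dx|_\sigma$, with $f\geq0$ smooth. In particular, $\phi$ is skeletal in this chart.

Apply Theorem~\ref{thm:regularity}(2) to the open cubes on which $f>0$. Over an open subset of $\sigma$ of full $\mu$-measure, we get $\phi=u\circ r$ with $u$ smooth, so that $\phi$ is smooth there. The closed set where $\phi$ is not smooth therefore meets each of these charts in a $\mu$-null set. Since $\mu$ is a Radon measure, this closed set is $\mu$-null. \qed

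\section{Examples}\label{sec:examples}
We conclude by showing that the exceptional sets in Theorems~\ref{thm:comparison} and~\ref{thm:regularity} cannot be removed, and that the latter fails for metrics that are not skeletal.

\begin{example}[Dense walls]\label{ex:dense}
Let $K=\mathbb C_p$, $X=\PP^1$ and $\sigma=(0,1)$. Choose $c_j\in K$, for $j\geq1$, such that the numbers $\log|c_j|$ form a dense subset of $\sigma$. The metric
\[\phi=\sum_{j\geq1}2^{-j}\max\bigl(\log|z-c_j|,0\bigr)\]
on $\mathcal O(1)$ is continuous and psh. Its measure is carried by the points associated with the discs $\{|z-c_j|\leq1\}$, so it gives no mass to $\sigma$. However, $u(x)=\sum_j2^{-j}\max(x,\log|c_j|)$, and $\MAR(u)$ has an atom at each $\log|c_j|$. In particular, $R$ is empty.
\end{example}

\begin{example}[A wall for a constant density]\label{ex:wall}
Let $X\subset(\PP^1)^3$ be the closure of the surface $w=z_2(1+z_1)$, and let $L=\mathcal O(5,5,5)$. We use the chart $(z_1,z_2)$ with $\sigma=(-1,1)^2$. Let $k$ be the convex function on $\R$ that vanishes on $(-\infty,-2]$, equals $(y+2)^2/2$ on $[-2,3]$, and has slope $5$ on $[3,\infty)$. Put
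\[\phi=k(\log|z_1|)+k(\log|w|)+5\max(\log|z_2|,1).\]
The last term is constant on $\U$. Away from $z_1=-1$, the pair $(z_1,w)$ is another system of torus coordinates. It has the same monomial valuations, with $\log|w|=x_2+\max(x_1,0)$. The toric formula in these coordinates, together with (M1) and (M2), gives $\MA(\phi)|_\U=2\,dx|_\sigma$.

On the other hand,
\[u(x)=k(x_1)+k\bigl(x_2+\max(x_1,0)\bigr)+5.\]
This function is not differentiable on the segment $\{x_1=0\}$, and $\MAR(u)$ gives that segment the mass $\int_{-1}^1(x_2+2)\,dx_2=4$. So $R=\sigma\setminus\{x_1=0\}$, and the real Monge--Amp\`ere equation holds exactly on the complement of a hypersurface.
\end{example}

\end{document}
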